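\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\lo}{\longrightarrow}
\newcommand{\sm}{\setminus}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\GPL}{\mathrm{G/PL}}

\begin{document}

\title{A rigidity theorem for unstable N\"obeling manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M(k)$ be the space obtained from a triangulated manifold $M$ by deleting all rational simplexes of dimension $\leq k$. We prove that homotopy equivalent closed manifolds have homeomorphic spaces $M(k)$ for every $k\geq 2$. This was known for $k\geq(\dim M-1)/2$, where $M(k)$ is a N\"obeling manifold. The bound $k\geq2$ is sharp, because $M(1)$ remembers rational Pontryagin classes of $M$.
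\bigskip
\\
{\bf Math. Subj. Class.:} 55M10, 54F45, 57R67, 57N35.
\end{abstract}

\section{Introduction}

Manifolds and polyhedra in this paper are PL, locally compact and separable unless we say otherwise. A manifold may have a boundary and need not be compact.

Let $M$ be a triangulated $m$-dimensional manifold without boundary. A linear simplex lying in a simplex of $M$ is called rational if its vertices have rational barycentric coordinates. Following Levin \cite{l1} we write $M(k)$ for what remains of $M$ when all rational simplexes of dimension $\leq k$ are deleted. It is a completely metrizable space of dimension $n=m-k-1$. By general position and the Baire theorem, the inclusion $O\cap M(k)\subset O$ is $n$-connected for every open $O\subset M$.

In the stable range $m\geq 2n+1$ these spaces are understood. By the characterization theorem of Ageev \cite{a}, Levin \cite{l1,l2} and Nag\'orko \cite{n1}, $M(k)$ is then locally homeomorphic to the universal $n$-dimensional N\"obeling space. By Nag\'orko's rigidity theorem \cite{n1}, such spaces are classified by their $n$-homotopy type. In particular $M(k)$ depends only on the homotopy type of $M$ when $k\geq (m-1)/2$.

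For $m\leq 2n$ we call $M(k)$ an unstable N\"obeling manifold. It is the triangulated counterpart of the space of points of $\R^m$ with at most $n$ rational coordinates, whose topology is the subject of a long-standing problem, see \cite[Problem 19.1]{g} and \cite{n2}. The methods of the stable theory break down here, since two $n$-cells in $M(k)$ may intersect in an essential way.

Our main result says that homotopy invariance nevertheless persists down to $k=2$, whatever the dimension of $M$.

\begin{theorem}\label{t1}
Let $f:M'\lo M$ be a homotopy equivalence of closed triangulated manifolds of dimension $m\geq5$. Then there is a homeomorphism
$$h:M'(2)\lo M(2)$$
such that $h(M'(k))=M(k)$ for every $k\geq2$. As a map into $M$, $h$ is homotopic to the restriction of $f$.
\end{theorem}

For $m\leq4$ every $k\geq2$ is in the stable range. Thus any two homotopy equivalent closed PL-manifolds become homeomorphic after countably many triangles are deleted from each of them. Nothing is assumed about the fundamental group, the tangent bundles or the Whitehead torsion of $f$. In particular, Novikov's topological invariance of the rational Pontryagin classes \cite{no} fails for homeomorphisms between complements of $2$-dimensional $\sigma$-compact sets.

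Our second result shows that triangles cannot be replaced by segments.

\begin{theorem}\label{t2}
Let $M$ and $M'$ be closed oriented triangulated $m$-dimensional manifolds, let $k\leq1$ and let $h:M(k)\lo M'(k)$ be a homeomorphism. Then for $0<8j<m$ the isomorphism $H^{4j}(M';\Q)\lo H^{4j}(M;\Q)$ induced by $h$ takes $p_j(M')$ to $p_j(M)$.
\end{theorem}

For example, let $m\geq9$ and let $M_l$, $l=0,1,2,\dots$, be the $S^{m-4}$-bundle over $S^4$ determined by $24l\in\pi_3(SO(m-3))=\Z$. These bundles are fiber homotopically trivial, and $p_1(M_l)$ is $48l$ times a generator. Hence the spaces $M_l(2)$ are all homeomorphic, while no two of the spaces $M_l(1)$ are.

The scheme of the proof of Theorem \ref{t1} is taken from \cite{l1} and goes back to \cite{b,klt}: we match partitions, move them to a rational position and refine them back and forth. In \cite{l1} the pieces of a partition are improved by general position, which requires $m\geq2n+1$. We improve them by surgery instead. The point is that a simplex of dimension $\geq5$ with its $2$-skeleton removed is simply connected and simply connected at infinity, so proper surgery on it is unobstructed.

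On the side of surgery the closest earlier result is the embedding theorem of Browder, Casson, Haefliger, Sullivan and Wall \cite[\S11]{w}, which transfers a submanifold of codimension $\geq3$ along a simple homotopy equivalence. Surgery performed one piece at a time appears in \cite{bq}. Removing a $2$-skeleton in order to apply a $\pi$-$\pi$ theorem is one of the devices in the construction of homology manifolds in \cite{bfmw}. The proper surgery that we use is due to Taylor \cite{t} and Maumary \cite{m}.

We do not obtain an intrinsic characterization of the unstable spaces, nor their complete classification. The converse of Theorem \ref{t1} is false (see the remark after its proof), and we do not know whether $M(1)$ determines $M$ up to homeomorphism.

\section{Preliminaries}

\subsection{General}\label{general}

We refer to \cite{rs} for PL-topology and to \cite{w} for compact surgery. A proper PL-map $f:V\lo W$ of manifolds of the same dimension is called an {\em equivalence} if $f^{-1}(\partial W)=\partial V$ and $f$ is a proper homotopy equivalence of the pairs $(V,\partial V)$ and $(W,\partial W)$. Any proper homotopy equivalence of these pairs can be put in this form by simplicial approximation and a push along collars.

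Let $U$ be open in a triangulated manifold $M$. A {\em rational polyhedron} in $U$ is the union of a family of rational simplexes which lie in $U$ and form a locally finite family there. The usual subdivision arguments work over $\Q$. Hence $U$ has arbitrarily fine triangulations by rational simplexes in which the members of a given locally finite family of rational polyhedra are subcomplexes.

We need the following fact from \cite[2.11]{l1}. Suppose that two locally finite families of closed subpolyhedra of $U$ are given and that the first consists of rational polyhedra. Then some PL-homeomorphism of $U$, homotopic to the identity, preserves each member of the first family and makes each member of the second rational. To get it, take a rational triangulation underlying the first family and a subdivision underlying the second, and move each new vertex slightly to a rational point of the same open simplex. We call this {\em moving to a rational position}.

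Let $\cT$ be a triangulation of a manifold $U$. We will always denote by $G$ the $2$-skeleton of $\cT$, by $R$ the simplicial neighborhood of $G$ in the second barycentric subdivision of $\cT$, and by $\dot R$ the frontier of $R$ in $U$. For a subcomplex $B$ we write $B^0=\cl(B\sm R)$. There is a PL-identification
\begin{equation}\label{collar}
R\sm G=\dot R\times[0,\infty)
\end{equation}
under which $\dot R=\dot R\times0$ and $(R\sm G)\cap\Delta=(\dot R\cap\Delta)\times[0,\infty)$ for every simplex $\Delta$ of $\cT$. If $B$ is a manifold then so are $B\cap R$, $B\cap\dot R$ and $B^0$.

\subsection{Full manifolds}\label{full}

We call a connected non-compact manifold $W$ {\em full} if it has one end and the natural map from its fundamental pro-group at infinity to $\pi_1(W)$ is an isomorphism. This property is an invariant of proper homotopy type.

\begin{proposition}\label{pfull}
Let $B$ be a connected triangulated manifold of dimension $\geq5$ with $2$-skeleton $G$. Then $B\sm G$ is full. If $B$ is full then $B^0$ is full as well.
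\end{proposition}
{\bf Proof.} Since $G$ has codimension $\geq3$, deleting $G$ from an open subset of $B$ changes neither its set of components nor their fundamental groups.

Let $Q$ be a subcomplex which contains $G$ and all but finitely many simplexes of $B$, and let $O$ be an open regular neighborhood of $Q$. The sets $O\sm G$ form a basis of neighborhoods of infinity in $B\sm G$. Since $Q$ contains the $2$-skeleton, $O\sm G$ is connected and
$$\pi_1(O\sm G)=\pi_1(Q)=\pi_1(B)=\pi_1(B\sm G).$$
Hence $B\sm G$ is full.

Now let $O$ run over the complements of the finite subcomplexes of $B$, including $O=B$. By (\ref{collar}), $O\cap B^0$ is a deformation retract of $O\sm G$. So the inclusion $O\cap B^0\subset O$ is bijective on components and on their fundamental groups. The sets $O\cap B^0$ form a basis of neighborhoods of infinity in $B^0$, and the second assertion follows. \hfill$\Box$

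\subsection{Proper surgery}\label{surgery}

All normal maps have degree one, and all normal maps and normal cobordisms are proper. We use two known theorems. The first is the proper $\pi$-$\pi$ theorem \cite[Chapter 3]{t}, see also \cite{m}, which we state for a target with one end.

\begin{theorem}\label{pipi}
Let $Y$ be a connected manifold of dimension $\geq6$ with one end, and let $\partial Y$ be the union of two manifolds $Y_1$ and $Y_2$ meeting along their common boundary. Assume that $Y_1$ is connected and has one end, and that the inclusion $Y_1\subset Y$ induces isomorphisms of the fundamental groups and of the fundamental pro-groups at infinity. Then every normal map to $(Y;Y_1,Y_2)$ which is an equivalence over $Y_2$ is normally cobordant, relative to $Y_2$, to one which is an equivalence over $Y$ and over $Y_1$.
\end{theorem}

The second is a case of Siebenmann's proper $s$-cobordism theorem \cite{s}. The torsion of a proper $h$-cobordism on $W$ lies in the group of infinite simple homotopy types of $W$, and the exact sequences of \cite{s} show that this group is zero when $W$ is full.

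\begin{theorem}\label{hcob}
Let $W$ be a full manifold of dimension $\geq5$. Suppose that a proper $h$-cobordism on $W$ is given, together with a product structure on its part over $\partial W$. Then this product structure extends over the whole cobordism.
\end{theorem}

We apply Theorem \ref{pipi} in the following form.

\begin{proposition}\label{psurg}
Let $W$ be a full manifold of dimension $\geq5$. Then every normal map $V\lo W$ which is an equivalence over $\partial W$ is normally cobordant, relative to the boundary, to an equivalence.
\end{proposition}
{\bf Proof.} Multiply the normal map by $[0,\infty)$ and put $Y=W\times[0,\infty)$, $Y_1=W\times0$ and $Y_2=\partial W\times[0,\infty)$. For a compact $C\subset W$ the complement of $C\times[0,r]$ in $Y$ projects to $W$ by a homotopy equivalence. Therefore $Y$ has one end, with fundamental pro-group $\pi_1(W)$. Since $W$ is full, Theorem \ref{pipi} applies. The part of the resulting normal cobordism that lies over $Y_1$ is the required one. \hfill$\Box$

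\subsection{Partitions and matchings}\label{match}

Our partitions and matchings are a variant of those in \cite{l1}. A {\em partition} $\cP$ of a polyhedron $P$ is a locally finite family of manifolds, called {\em blocks}, with the following properties: the blocks are closed subpolyhedra of $P$, their geometric interiors are disjoint and cover $P$, and the boundary of each block is a union of blocks. A union of blocks which meets the interior of a block $B$ contains $B$. We denote by $P_{\leq4}$ the union of the blocks of dimension $\leq4$. A partition is {\em admissible} if all its blocks of dimension $\geq5$ are full.

A PL-map $f:P'\lo P$ is a {\em blockwise equivalence} for $\cP$ if, for every block $B$, the set $B'=f^{-1}(B)$ is a manifold and $f:B'\lo B$ is an equivalence. The sets $B'$ then form a partition $\cP'$ of $P'$ with the same inclusion relations, and $\cP'$ is admissible if $\cP$ is. We call $f$ a {\em matching} if in addition it is a PL-homeomorphism over $P_{\leq4}$.

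Recall that if a proper map of polyhedral pairs is a proper homotopy equivalence on both terms, then it is a proper homotopy equivalence of pairs, and a homotopy inverse given on the subspace can be extended. Induction on the dimension of the blocks gives the usual gluing property: a blockwise equivalence is a proper homotopy equivalence over every union of blocks. The same induction shows that a matching $P'\lo P$ has a homotopy inverse $P\lo P'$ which is a matching for $\cP'$ and induces the inverse correspondence of blocks.

\subsection{Normal structures}\label{normal}

We recall Sullivan's description of normal maps, see \cite[\S10]{w} and \cite{mm}, in a form suited to partitions. Fix an integer $N$ much larger than all the dimensions involved.

A {\em normal structure} on a polyhedron $P$ consists of a PL $\R^N$-bundle $p:E\lo P$ and a map $t:E\lo\R^N\cup\{\infty\}$. It is required that $t$ extends continuously, with value $\infty$, to the fiberwise one-point compactification of $E$, and has degree $\pm1$ on each compactified fiber. The {\em trivial} structure is $P\times\R^N$ with $t$ the projection. A {\em concordance} is a normal structure on $P\times[0,1]$. A homotopy of $t$, or a concordance, given over a closed subpolyhedron of $P$ extends over $P$.

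Let $\cP$ be a partition of $P$ and put $Z=t^{-1}(0)$ and $Z_B=Z\cap p^{-1}(B)$. We call the structure {\em regular} for $\cP$ if a PL-identification $t^{-1}(\R^N)=Z\times\R^N$ is given under which $t$ is the projection and the part lying over each block $B$ is $Z_B\times\R^N$. Then $Z_B\times\R^N$ is open in the manifold $p^{-1}(B)$. Hence $Z_B$ is a manifold with boundary $Z_{\partial B}$, and $p:Z_B\lo B$ is a normal map. We say that the structure {\em presents} the map $p:Z\lo P$. A structure which is regular for $\cP$ is regular for every partition whose blocks are unions of blocks of $\cP$. The trivial structure presents the identity.

The following facts are standard. The first is the definition of $\GPL$, together with the stability of PL-bundles. The other two are transversality and the Pontryagin--Thom construction, which apply to proper maps without change.

\begin{itemize}
\item[(N1)] Let $Q$ be a closed subpolyhedron of $P$. The normal structures on $P$ which are trivial over $Q$, taken up to concordance relative to $Q$, correspond to the homotopy classes of maps $(P,Q)\lo(\GPL,*)$. The space $\GPL$ is simply connected and $\pi_2(\GPL)=\Z/2$.

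\item[(N2)] Let a normal structure on a manifold $B$ be regular over $\partial B$. Then a homotopy of $t$ relative to $\partial B$ makes it regular over $B$. Concordant regular structures present normally cobordant maps, and every normal cobordism of the presented map relative to the boundary is realized by a homotopy of $t$ relative to $\partial B$.

\item[(N3)] Let $f:B'\lo B$ be an equivalence. Then a normal structure on $\partial B$ presenting $f|\partial B'$ extends to a normal structure on $B$ presenting $f$.
\end{itemize}

By (N3) and induction on the blocks, every matching $P'\lo P$ is presented by a normal structure which is trivial over $P_{\leq4}$.

\subsection{Constructing and comparing matchings}\label{compare}

\begin{proposition}\label{pexist}
Let $\cP$ be a partition of $P$ and let $Q$ be a union of blocks. Assume that every block not contained in $Q$ is full and has dimension $\geq5$. Let a normal structure on $P$ present a blockwise equivalence over $Q$. Then after a homotopy of $t$ relative to $Q$ it presents a blockwise equivalence over $P$.
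\end{proposition}
{\bf Proof.} Suppose that this has been achieved over $Q$ and over the blocks of dimension $<d$. Let $B\not\subset Q$ be a block of dimension $d$. By gluing, the structure presents an equivalence over $\partial B$. By (N2) and Proposition \ref{psurg}, a homotopy of $t$ over $B$, relative to $\partial B$, makes it present an equivalence over $B$. Perform these homotopies for all such $B$ at once, extend them over $P$ relative to $Q$, and pass to $d+1$. \hfill$\Box$

\begin{proposition}\label{punique}
Let $\cP$ be an admissible partition of $P$ and let $f_i:P_i\lo P$, $i=0,1$, be matchings. Assume that they are presented by normal structures which are trivial over $P_{\leq4}$ and concordant relative to $P_{\leq4}$. Then there is a PL-homeomorphism $\phi:P_0\lo P_1$ such that $\phi(f_0^{-1}(B))=f_1^{-1}(B)$ for every block $B$ and $f_1\circ\phi$ is homotopic to $f_0$.
\end{proposition}
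{\bf Proof.} Put $I=[0,1]$ and partition $P\times I$ into the blocks $B\times0$, $B\times1$ and $B\times I$. Apply Proposition \ref{pexist} to the concordance, with $Q=(P\times\partial I)\cup(P_{\leq4}\times I)$. We get a blockwise equivalence $Z\lo P\times I$ which is $f_i$ over $P\times i$ and the identity over $P_{\leq4}\times I$.

Each $Z_{B\times I}$ is a proper $h$-cobordism from $f_0^{-1}(B)$ to $f_1^{-1}(B)$. If $\dim B\leq4$ it is already a product. If $\dim B\geq5$ then $f_0^{-1}(B)$ is full, and by Theorem \ref{hcob} a product structure on $Z_{\partial B\times I}$ extends over $Z_{B\times I}$. By induction on $\dim B$ we obtain a PL-homeomorphism $P_0\times I\lo Z$ which respects the blocks and is the identity on $P_0\times0$. Its restriction to $P_0\times1$ is $\phi$, and its composition with the projection of $Z$ to $P$ is the required homotopy. \hfill$\Box$

\subsection{A modification along the 2-skeleton}\label{twist}

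Let $\cP$ be a partition of a manifold $U$ without boundary into blocks of dimension $\geq3$, and let $\cT$ be a triangulation of $U$ in which the blocks are subcomplexes. In the notation of \ref{general}, the manifolds
$$B\cap R,\quad B\cap\dot R,\quad B^0\qquad(B\in\cP)$$
form a finer partition of $U$, which we denote by $\cP_R$.

A normal structure on $U$ need not be trivial near $G$, because $\pi_2(\GPL)\neq0$. The next proposition says that this affects only the map presented over $R$, and that its domain can be taken to be $R$ itself. It is proved in the Appendix.

\begin{proposition}\label{ptwist}
Every normal structure on $U$ which is trivial over $U_{\leq4}$ is concordant, relative to $U_{\leq4}$, to one which over $R$ presents a blockwise equivalence $\tau:R\lo R$ for $\cP_R$ with $\tau^{-1}(B\cap R)=B\cap R$ and $\tau^{-1}(B\cap\dot R)=B\cap\dot R$ for every $B\in\cP$.
\end{proposition}

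Suppose that $f^*:U^*\lo U$ is a blockwise equivalence for $\cP_R$ which is such a map $\tau$ over $R$ and the identity over $U_{\leq4}$. Then $U^*$ contains a copy of $R$ and hence a closed copy $G^*$ of $G$. Using (\ref{collar}) on both sides, define
$$g^*:U^*\sm G^*\lo U\sm G$$
to be $f^*$ over $U^0$ and $(\tau|\dot R)\times{\rm id}$ over $\dot R\times[0,\infty)$. By gluing, $g^*$ is a matching for the partition $\{B\sm G:B\in\cP\}$, and
$$(g^*)^{-1}(B\sm G)=(f^*)^{-1}(B)\sm G^*.$$
The maps $g^*$ and $f^*$ agree on $(f^*)^{-1}(U^0)$, which is a deformation retract of $U^*\sm G^*$. So they are homotopic as maps from $U^*\sm G^*$ into $U$. We say that $g^*$ is obtained from $f^*$ by {\em deleting the $2$-skeleton}.

\section{Proof of Theorem \ref{t1}}

We may assume that $M$ is connected. The proof rests on two propositions. The first produces an initial matching and the second refines a given one.

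\begin{proposition}\label{p1}
Let $f:M'\lo M$ be a homotopy equivalence of closed connected manifolds of dimension $m\geq5$, and let $G$ be the $2$-skeleton of a triangulation of $M$. Then there are a compact $2$-dimensional polyhedron $G'\subset M'$ and an equivalence $M'\sm G'\lo M\sm G$ which, as a map into $M$, is homotopic to the restriction of $f$.
\end{proposition}

\begin{proposition}\label{p2}
Let $\cP$ be an admissible partition of a manifold $U$ without boundary into blocks of dimension $\geq3$, and let $f:U'\lo U$ be a matching for $\cP$. Let $\cT$ be any triangulation of $U$ in which the blocks are subcomplexes, let $G$ be its $2$-skeleton and put
$$\cQ=\{\Delta\sm G:\Delta\in\cT,\ \dim\Delta\geq3\}.$$
Then $\cQ$ is an admissible partition of $U\sm G$. There are a closed $2$-dimensional polyhedron $G'\subset U'$ and a matching $g:U'\sm G'\lo U\sm G$ for $\cQ$ such that
$$g^{-1}(B\sm G)=f^{-1}(B)\sm G'\quad\text{for every }B\in\cP.$$
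As a map into $U$, $g$ is homotopic to the restriction of $f$.
\end{proposition}

We first deduce the theorem.
\\\\
{\bf Proof of Theorem \ref{t1}.} Fix metrics on $M$ and $M'$ and enumerate the rational simplexes of each of them. For $i=0,1,2,\dots$ we construct open sets
$$M(2)\subset U_i\subset M,\qquad M'(2)\subset U_i'\subset M',$$
admissible partitions $\cP_i$ and $\cP'_i$ of these sets into rational polyhedra of dimension $\geq3$, and a matching $f_i:U_i'\lo U_i$. The block of $\cP_i'$ corresponding to $B\in\cP_i$ is denoted by $B'$.

For $i=0$ apply Proposition \ref{p1} to the given triangulation of $M$ and move $G'$ to a rational position. Put $U_0=M\sm G$ and $U_0'=M'\sm G'$, each partitioned into a single block. These partitions are admissible by Proposition \ref{pfull}.

Let $i$ be odd. Triangulate $U_{i-1}$ by rational simplexes of diameter $<1/i$. Do this so that the blocks of $\cP_{i-1}$, and the intersections of $U_{i-1}$ with the first $i$ rational simplexes of $M$, are subcomplexes. Apply Proposition \ref{p2} to $f_{i-1}$ and this triangulation. By \ref{general}, move first $G'$ in $U'_{i-1}$, and then the new blocks in $U'_{i-1}\sm G'$, to a rational position, preserving the old blocks. Put $U_i=U_{i-1}\sm G$, $U_i'=U_{i-1}'\sm G'$ and $\cP_i=\cQ$, and let $f_i$ be the resulting matching.

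If $i>0$ is even we do the same with the roles of $M$ and $M'$ exchanged. This is possible because matchings have inverses, see \ref{match}.

The construction has the following properties.

\begin{itemize}
\item[(1)] $\bigcap U_i=M(2)$ and $\bigcap U_i'=M'(2)$.

\item[(2)] For $B\in\cP_{i-1}$ the set $B\cap U_i$ is a union of blocks of $\cP_i$, and $B'\cap U_i'$ is the union of the corresponding blocks of $\cP_i'$.

\item[(3)] For odd $i$, the closure in $M$ of a block of $\cP_i$ is a simplex of diameter $<1/i$ lying in $U_{i-1}$. For even $i>0$ the same holds for $\cP_i'$ and $U'_{i-1}$.

\item[(4)] Let $k\geq2$. A point of $M(2)$ lies outside $M(k)$ if and only if it belongs to a block of dimension $\leq k$ of some $\cP_i$. The same holds in $M'$.
\end{itemize}

Properties (1) and (4) hold because everything we delete and all the blocks are rational, and because the trace of each rational simplex eventually becomes a subcomplex.

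Let $x\in M'(2)$. Denote by $B_i'(x)$ the block of $\cP_i'$ whose interior contains $x$ and by $B_i(x)$ the corresponding block of $\cP_i$. By (2), both sequences of blocks decrease. For odd $i$, property (3) shows that $\cl B_i(x)$ is a compact subset of $B_{i-1}(x)$ of diameter $<1/i$. Hence $\bigcap B_i(x)$ is a single point $h(x)$, and $h(x)\in M(2)$ by (1). A block of $\cP_i'$ which contains $x$ contains $B'_i(x)$, and therefore
\begin{equation}\label{carry}
h(B'\cap M'(2))\subset B\quad\text{for all }i\text{ and }B\in\cP_i.
\end{equation}
The union of the blocks of $\cP_i'$ containing $x$ is a neighborhood of $x$. For odd $i$, by (\ref{carry}) and (3), $h$ sends this neighborhood into the $1/i$-ball about $h(x)$. Thus $h$ is continuous.

In the same way we get a continuous map $h':M(2)\lo M'(2)$ with $h'(B\cap M(2))\subset B'$ for all the blocks. Then $h'(h(x))\in B_i'(x)$ for every $i$, so $h'(h(x))=x$ by (3). Likewise $h\circ h'$ is the identity. Thus $h$ is a homeomorphism and carries $B'\cap M'(2)$ onto $B\cap M(2)$. Corresponding blocks have the same dimension, so (4) gives $h(M'(k))=M(k)$ for all $k\geq2$.

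Finally, $h(x)$ and $f_1(x)$ both lie in the simplex $\cl B_1(x)$. Hence $h$ is linearly homotopic in $M$ to the restriction of $f_1$, which is homotopic to the restriction of $f$. \hfill$\Box$
\\

The argument uses only the equivalence $f_0$ between the full manifolds $U_0'$ and $U_0$. Both $\mathbb CP^3$ and $S^2\times S^4$ contain the full manifold $S^2\times\R^4$ as the complement of a $2$-sphere, which we may take to be rational. So $\mathbb CP^3(2)$ and $(S^2\times S^4)(2)$ are homeomorphic, although the two manifolds are not homotopy equivalent.
\\\\
{\bf Proof of Proposition \ref{p1}.} This is the argument of the embedding theorem in \cite[\S11]{w}, with $R$ in place of a tubular neighborhood. We use that $M^0\subset M$ induces an isomorphism of the fundamental groups, and we write $L^h_*$ for the surgery groups of this group with its orientation character.

Present $f$ by a normal structure and apply Proposition \ref{ptwist} to the partition of $M$ with a single block. By (N2), $f$ is normally cobordant to a map
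$$f^*:M^*=R\cup V\lo R\cup M^0=M$$
which is $\tau$ on $R$. Since $\tau$ is an equivalence, the surgery obstruction of $V\lo M^0$ relative to the boundary equals the obstruction of $f^*$ in $L^h_m$. This is zero because $f$ is a homotopy equivalence. After surgery in the interior of $V$ we may assume that $V\lo M^0$ is an equivalence.

A normal cobordism from $f$ to $f^*$ has an obstruction in $L^h_{m+1}$. By Wall's realization theorem, the negative of this obstruction is realized by a normal cobordism, relative to the boundary, from $V\lo M^0$ to another equivalence. Extend it by a product over $R$, attach it, and keep the notation $V$, $M^*$, $f^*$ for the new end. The obstruction is now zero, so surgery turns the cobordism into an $h$-cobordism from $M'$ to $M^*$ over $M$.

In the same way attach an $h$-cobordism on $V$, trivial over $\partial V$, chosen so that the total Whitehead torsion is zero. By the $s$-cobordism theorem we may then identify $M'$ with $M^*$ so that $f$ is homotopic to $f^*$. Deleting the $2$-skeleton as in \ref{twist} gives the required equivalence. \hfill$\Box$
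\\\\
{\bf Proof of Proposition \ref{p2}.} The partition $\cQ$ is admissible by Proposition \ref{pfull} applied to the simplexes of $\cT$. The rest of the proof has two parts.
\\\\
{\bf Finding $G'$.} Present $f$ by a normal structure which is trivial over $U_{\leq4}$, and change it by a concordance as in Proposition \ref{ptwist}. It then presents a blockwise equivalence for $\cP_R$ over $R\cup U_{\leq4}$. The remaining blocks of $\cP_R$ are the manifolds $B^0$ with $B\in\cP$ and $\dim B\geq5$. They are full by Proposition \ref{pfull}. By Proposition \ref{pexist}, after a further homotopy the structure presents a blockwise equivalence $f^*:U^*\lo U$ for $\cP_R$ which is $\tau$ over $R$ and the identity over $U_{\leq4}$.

By gluing, $f^*$ is a matching for $\cP$. The structures presenting $f$ and $f^*$ are concordant relative to $U_{\leq4}$. By Proposition \ref{punique} we may identify $U'$ with $U^*$ so that $f$ and $f^*$ are homotopic and the blocks of $\cP$ have the same preimages under both maps. Deleting the $2$-skeleton gives a closed $2$-dimensional polyhedron $G'\subset U'$ and a matching
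$$g^*:U'\sm G'\lo U\sm G$$
for the partition $\cP_G=\{B\sm G:B\in\cP\}$. It satisfies $(g^*)^{-1}(B\sm G)=f^{-1}(B)\sm G'$ and is homotopic in $U$ to the restriction of $f$. The partition $\cP_G$ is admissible by Proposition \ref{pfull}.
\\\\
{\bf Subdividing the blocks.} Let $A=U_{\leq4}\sm G$ and let $C$ be the $4$-skeleton of $\cT$ with $G$ removed. These are the unions of the blocks of dimension $\leq4$ of $\cP_G$ and of $\cQ$ respectively. Present $g^*$ by a normal structure which is trivial over $A$.

Let $K$ be the union of the simplexes of the first barycentric subdivision of $\cT$ which miss $G$. The standard deformation retraction of $U\sm G$ onto $K$ preserves every set $\Delta\sm G$. So it deforms the pair $(C,A)$ onto $(C\cap K,A\cap K)$. The vertices of $C\cap K$ are barycenters of simplexes of dimensions $3$ and $4$, and hence $C\cap K$ is a graph. Since $\GPL$ is simply connected, (N1) shows that after a concordance relative to $A$ the structure is trivial over $C$.

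The blocks of $\cQ$ not contained in $C$ are full and have dimension $\geq5$. By Proposition \ref{pexist}, after a homotopy relative to $C$ the structure presents a matching $g_1:W\lo U\sm G$ for $\cQ$.

Every block of $\cP_G$ is a union of blocks of $\cQ$, so by gluing $g_1$ is also a matching for $\cP_G$. The structures presenting $g^*$ and $g_1$ are concordant relative to $A$. Proposition \ref{punique}, applied to $\cP_G$, gives a PL-homeomorphism $\phi:U'\sm G'\lo W$ which takes $f^{-1}(B)\sm G'$ onto $g_1^{-1}(B\sm G)$ for every $B\in\cP$ and for which $g_1\circ\phi$ is homotopic to $g^*$. The matching $g=g_1\circ\phi$ has the required properties. \hfill$\Box$

\section{Proof of Theorem \ref{t2}}

Put $X=M(k)$ and $X'=M'(k)$. The theorem is vacuous unless $m\geq9$, which we assume. Since $k\leq1$, the inclusion $O\cap X\subset O$ is $(m-2)$-connected for every open $O\subset M$, and likewise in $M'$. For an open $O\subset M$ put
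$$O^h=M'\sm\cl h(X\sm O).$$
This is an open set with $O^h\cap X'=h(O\cap X)$. So $h$ identifies the homotopy groups of $O$ and $O^h$ in dimensions $\leq m-3$. Since $X'$ is dense, $O^h\subset\cl h(O\cap X)$. Hence a basis of neighborhoods $O$ of a point $x\in X$ gives a basis of neighborhoods $O^h$ of $h(x)$.

We use the flattening theorem of Chapman \cite{c} and Quinn \cite{q}, see also \cite[Chapter 6]{dv}. It says that a closed $(m-2)$-manifold topologically embedded in an $m$-manifold, $m\geq5$, is locally flat if at each of its points the complement has the local homotopy groups of a circle.

\begin{proposition}\label{pflat}
Let $\Sigma\subset X$ be a closed $(m-2)$-manifold which is topologically locally flat in $M$. Then $\Sigma'=h(\Sigma)$ is locally flat in $M'$.
\end{proposition}
{\bf Proof.} Let $x\in\Sigma$. Choose a basis $D_0\supset D_1\supset\cdots$ of open neighborhoods of $x$ such that $(D_i,D_i\cap\Sigma)$ is homeomorphic to $(\R^m,\R^{m-2})$, $\cl D_{i+1}\subset D_i$ and $\cl D_{i+1}^h\subset D_i^h$. Put $A_i=D_i\sm\Sigma$ and $E_i=A_i^h=D_i^h\sm\Sigma'$. Each $A_i$ is homotopy equivalent to a circle. Hence $E_i$ is connected, $\pi_1(E_i)=\Z$, the inclusions $E_{i+1}\subset E_i$ induce isomorphisms of $\pi_1$, and the universal cover $\widetilde E_i$ is $(m-3)$-connected. We handle the remaining dimensions by duality.

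Take cohomology with local coefficients in the group ring of $\pi_1(A_0)=\pi_1(E_0)$, and let $q\leq2$. By the five lemma, for every compact $C\subset A_0$ the restriction
$$H^q(A_0,A_0\sm C)\lo H^q(A_0\cap X,(A_0\sm C)\cap X)$$
is an isomorphism, and the same holds for $E_0$ and $X'$. So if $C\subset A_0$ and $C'\subset E_0$ are compact and $h(C\cap X)=C'\cap X'$, we have a natural isomorphism
\begin{equation}\label{supports}
H^q(A_0,A_0\sm C)=H^q(E_0,E_0\sm C').
\end{equation}

We claim that $H^q_c(E_2)\lo H_c^q(E_0)$ is zero. Consider a class supported on a compact set $C'\subset E_2$ and put $C=\cl h^{-1}(C'\cap X')$. Then $h(C\cap X)=C'\cap X'$. In particular $C$ misses $\Sigma$, so $C$ is a compact subset of $A_1$. By Poincar\'e duality $H^q_c(A_1)=H_{m-q}(\widetilde A_1)=0$. Hence the class corresponding to ours under (\ref{supports}) dies when $C$ is enlarged to some compact $C_1\subset A_1$. The set $C_1'=C'\cup\cl h(C_1\cap X)$ is a compact subset of $E_0$ with $h(C_1\cap X)=C_1'\cap X'$. By (\ref{supports}) our class dies when $C'$ is enlarged to $C_1'$. This proves the claim.

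By Poincar\'e duality, $H_r(\widetilde E_2)\lo H_r(\widetilde E_0)$ is zero for $r\geq m-2$, and hence for all $r>0$. The same holds for each inclusion $\widetilde E_{i+2}\subset\widetilde E_i$. By the eventual Hurewicz theorem \cite[\S5]{q}, a sufficiently long composition of homologically trivial maps between simply connected complexes of bounded dimension is null-homotopic. So $\widetilde E_i\subset\widetilde E_0$ is null-homotopic for large $i$. Since $D_0$ may be arbitrarily small, the complement of $\Sigma'$ has the local homotopy groups of a circle at $h(x)$, and the flattening theorem applies. \hfill$\Box$
\\\\
{\bf Proof of Theorem \ref{t2}.} Put $c=m-4j$, so that $2c>m$. By Serre's theorem \cite{se}, a non-zero multiple of every class in $H^c(M;\Z)$ is induced by a map to $S^c$. Taking preimages of generic points, we see that $H_{4j}(M;\Q)$ is spanned by the classes of closed oriented submanifolds $Q$ with product neighborhoods $Q\times\R^c$. Such a class is carried by $\Sigma=Q\times S^{c-2}$, an $(m-2)$-manifold with a product neighborhood $O=\Sigma\times\R^2$ in $M$.

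We may assume that $\Sigma\subset X$. Indeed, in the closure of the group of PL-homeomorphisms within the homeomorphism group of $M$, those moving $\Sigma$ off a given segment form an open dense set. By the Baire theorem, some homeomorphism close to the identity moves $\Sigma$ off all rational segments.

By Proposition \ref{pflat}, $\Sigma'=h(\Sigma)$ is locally flat. By \cite{ks} a locally flat submanifold of codimension two in a manifold of dimension $\geq5$ has a normal plane bundle. The angular coordinate of $\R^2$ defines a class in $H^1(O\sm\Sigma;\Z)$. It corresponds under $h$ to a class in $H^1(O^h\sm\Sigma';\Z)$ which takes the values $\pm1$ on the small meridians of $\Sigma'$, because these generate the groups $\pi_1(E_i)$ above. A circle bundle with a class that restricts to a generator on each fiber is trivial. So the normal bundle of $\Sigma'$ is trivial.

Thus $h|\Sigma$ extends to a homeomorphism between neighborhoods $\Sigma\times\R^2\subset M$ and $\Sigma'\times\R^2\subset M'$. By the topological invariance of the rational Pontryagin classes \cite{no}, $h^*(p_j(M')|\Sigma')=p_j(M)|\Sigma$. Since the submanifolds $\Sigma$ carry a spanning set of $H_{4j}(M;\Q)$, the theorem follows. \hfill$\Box$

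\section{Appendix}

We prove Proposition \ref{ptwist}, keeping the notation of \ref{twist}.

\subsection{The handles of $R$}\label{handles}

For a simplex $s$ of $G$ let $H_s$ be the star of the barycenter of $s$ in the second barycentric subdivision of $\cT$. These stars form the usual handle decomposition of $R$, see \cite[Chapter 6]{rs}. Let $R_1$ be the union of the $H_s$ with $\dim s\leq1$.

Let $s$ be a $2$-simplex. Denote by $L_s$ its link in $\cT$, by $L_s(B)$ its link in a subcomplex $B\supset s$, and write $cL$ for the cone on $L$. There is an identification $H_s=D^2\times cL_s$ under which
$$H_s\cap R_1=\partial D^2\times cL_s,\qquad H_s\cap\dot R=D^2\times L_s,\qquad H_s\cap B=D^2\times cL_s(B)$$
for every subcomplex $B\supset s$. The handle $H_s$ misses the subcomplexes which do not contain $s$, and the handles of different $2$-simplexes are disjoint.

Let $B_s$ be the block whose interior contains the interior of $s$. Then $L_s(B_s)$ is a sphere of dimension $\dim B_s-3$. For every other block $B\supset s$, $L_s(B)$ is a ball with boundary $L_s(\partial B)$.

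Denote by $\mathcal S$ the set of the $2$-simplexes not contained in $U_{\leq4}$. For $s\in\mathcal S$ we have $\dim B_s\geq5$, so the sphere $L_s(B_s)$ has dimension $\geq2$. Fix a point $y_s$ in it. Let $F$ be the union of $U_{\leq4}$, $R_1$ and the handles $H_s$ with $s\subset U_{\leq4}$. Then $R\cup U_{\leq4}$ is obtained from $F$ by attaching the handles $H_s$, $s\in\mathcal S$, along $\partial D^2\times cL_s$.

The polyhedron $F$ deformation retracts onto the union of $U_{\leq4}$ and the $1$-skeleton of $\cT$. So by (N1) the given normal structure is concordant, relative to $U_{\leq4}$, to one which is trivial over $F$. Again by (N1), a structure on $R\cup U_{\leq4}$ which is trivial over $F$ is determined, up to concordance relative to $F$, by its restrictions to the discs $D^2\times y_s$, $s\in\mathcal S$. Each restriction is an element of $\pi_2(\GPL)=\Z/2$. Let $a_s$ be these elements for the given structure.

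Concordances extend from $R\cup U_{\leq4}$ to $U$. It therefore suffices to find a map $\tau$ as in Proposition \ref{ptwist} and a presentation of it which is trivial over $F$ and has the same elements $a_s$.

\subsection{Twisting the 2-handles}

Let ${\rm G}_q$ be the space of self-homotopy equivalences of $S^{q-1}$. For $q\geq3$ the natural homomorphism $\pi_2({\rm G}_q)\lo\pi_2(\GPL)$ is onto. Indeed, the based self-equivalences of $S^2$ have second homotopy group $\pi_4(S^2)$. Its generator suspends to the stable class $\eta^2$, which has Kervaire invariant one and so gives the non-zero element of $\pi_2(\GPL)$.

Let $\tau$ be the identity on $R\cap F$. For $s\in\mathcal S$ choose a PL-map
$$\theta_s:D^2\times L_s(B_s)\lo L_s(B_s)$$
which is the projection over $\partial D^2$ and represents an element of $\pi_2({\rm G}_q)$, $q=\dim B_s-2$, with image $a_s$. Extend it to a map $\theta_s:D^2\times L_s\lo L_s$ which is the projection over $\partial D^2$ and sends $D^2\times L_s(B)$ into $L_s(B)$ for every block $B\supset s$. This is done by induction on $\dim B$, using that $L_s(B)$ is a ball for $B\neq B_s$. In doing so we send the interior of $D^2\times L_s(B)$ into the interior of $L_s(B)$.

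Define $\tau(u,y)=(u,\theta_s(u,y))$ on $D^2\times L_s$. Now $\tau$ is defined on $(D^2\times L_s)\cup(\partial D^2\times cL_s)$. Extend it over the balls $D^2\times cL_s(B)$, in order of increasing dimension, by coning from an interior point of each ball.

On $D^2\times L_s(B_s)$ the map $\tau$ is a fiber homotopy equivalence which is the identity on the boundary. All the other pieces $D^2\times L_s(B)$ and $D^2\times cL_s(B)$ are balls. By induction and gluing, $\tau$ is an equivalence on each of these pieces. Hence it is an equivalence on each $B\cap\dot R$ and each $B\cap R$. By construction each of these manifolds is its own preimage.

Start with the trivial structure over $F$. Use (N3) to extend it, first over the pieces $D^2\times L_s(B)$ and then over the pieces $D^2\times cL_s(B)$, in order of increasing dimension, to a structure presenting $\tau$. Over $D^2\times L_s(B_s)$ this structure is the normal invariant, relative to the boundary, of the fiber homotopy equivalence defined by $\theta_s$. That normal invariant is the pull-back from $D^2$ of the image of $[\theta_s]$ in $\pi_2(\GPL)$. Thus its restriction to $D^2\times y_s$ is $a_s$, and Proposition \ref{ptwist} is proved. \hfill$\Box$

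\end{document}
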